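\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{On the Expansion of Uniformly Random Regular 2-Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60C05, 60B20; Secondary 05B07, 05E45}
\keywords{random triple system, high-dimensional expander, spectral gap, switching, size biased coupling}

\begin{abstract}
Let $X$ be chosen uniformly from the $2$-dimensional simplicial complexes on $n$ vertices in which every pair of vertices lies in exactly $d$ triangles. We prove that with high probability every vertex link of $X$ has second eigenvalue $O(\sqrt d)$, with no restriction on $d=d(n)$. Hence the nontrivial spectrum of the Laplacian on edges lies in $d\pm O(\sqrt d)$, and $\pi_1(X)$ has property (T) once $d$ exceeds a constant. For $d\ge d_0(\varepsilon)$ we also show that the coboundary expansion of $X$ is $(1/3\pm\varepsilon)d$ over all abelian groups simultaneously. The constant $1/3$ is the best possible, and in particular $H_1(X;\mathbb Z)=0$. The main tool is a size biased coupling built from switchings along alternating trails. These switchings may change a large part of the complex, but they add at most four edges to a prescribed link.
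\end{abstract}

\maketitle

\section{Introduction}

Random regular graphs are the basic examples of expanders. If $A$ is the adjacency matrix of a $d$-regular graph, let $\lambda(A)$ be the largest absolute value of its eigenvalues on the vectors orthogonal to $\one$. Kahn and Szemer\'edi \cite{FKS} proved that $\lambda(A)=O(\sqrt d)$ for graphs built from independent random permutations, and Friedman \cite{Fr} found the sharp constant for fixed $d$. The uniform distribution on simple graphs is harder to study when $d$ grows. The bound $O(\sqrt d)$ was obtained for $d=o(\sqrt n)$ in \cite{BFSU}, for $d=O(n^{2/3})$ in \cite{CGJ}, and in the remaining range in \cite{TY}. The approach of Cook, Goldstein and Johnson \cite{CGJ} turns switchings into size biased couplings, and so works in the uniform model directly. Zhu \cite{Zhu} showed that, with suitably designed switchings, it also controls biregular graphs and their codegree matrices.

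In dimension two there are two inequivalent notions of expansion. The spectral notion goes back to Garland \cite{Ga}, and coboundary expansion to Linial and Meshulam \cite{LiM} and Gromov \cite{Gr}. When triangles are chosen independently, both hold as soon as the expected number of triangles on an edge is a large multiple of $\log n$ \cite{DK,GW}. The integer homology of that model is also understood \cite{HKP,LP}. The logarithm is needed there to cover every edge. To avoid it, Lubotzky and Meshulam \cite{LuM} superposed boundedly many independent Latin squares, and Lubotzky, Luria and Rosenthal \cite{LLR} superposed independent Steiner systems. Both papers obtain coboundary expanders over $\mathbb F_2$. These constructions are the analogues of the permutation model: each link is a union of independent perfect matchings.

\subsection{Random regular 2-complexes}
Let $V=[n]$ and $1\le d\le n-2$. Denote by $\X=\X_{n,d}$ the set of families $X\subset\binom V3$ such that each pair of vertices lies in exactly $d$ members of $X$. We regard $X$ as a $2$-complex with complete $1$-skeleton. In design theory it is called a simple triple system of index $d$. Such a system exists if and only if $2\mid d(n-1)$ and $6\mid dn(n-1)$ \cite{De}, and we always assume these conditions. The \emph{link} $L_u$ of a vertex $u$ is the $d$-regular graph on $V\setminus\{u\}$ whose edges are the pairs $xy$ with $uxy\in X$. We identify it with its adjacency matrix, and set
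\[
\lambda(X)=\max_{u\in V}\lambda(L_u),\qquad p=\frac d{n-2}.
\]

We ask whether a uniformly random element of $\X$ is an expander. To our knowledge this was not known in either sense, for bounded or for growing $d$. Work on uniformly random designs has concentrated on index one, where links are matchings. Kwan's comparison with the triangle removal process \cite{Kw} transfers only events of probability $\exp(-n^{2-c})$, whereas a random graph of fixed degree fails to expand with polynomially small probability. Cycle switchings give finer information on Latin squares \cite{CGW,KS,AM}, and they are the closest precedent for the operations used here.

The first theorem answers the spectral question for all degrees.

\begin{theorem}\label{thm:links}
For every $K>0$ there is $\alpha=\alpha(K)$ such that, for all $n$ and $d$, a uniformly random $X\in\X_{n,d}$ satisfies
\[
\P\big(\lambda(X)\le\alpha\sqrt d\big)\ge 1-n^{-K}.
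\]
\end{theorem}

The order $\sqrt d$ is optimal for $d\le n/2$, since the trace of $L_u^2$ gives $\lambda(L_u)^2\ge d(n-1-d)/(n-2)$. For larger $d$, applying the theorem to the complement of $X$ gives the optimal order $\sqrt{n-1-d}$.

For an abelian group $G$, a \emph{cochain} is an antisymmetric function $\phi$ from ordered pairs of distinct vertices to $G$. It is a \emph{coboundary} if $\phi(x,y)=g(y)-g(x)$ for some $g:V\to G$. Put $\delta\phi(x,y,z)=\phi(x,y)+\phi(y,z)+\phi(z,x)$, and let $\delta_X\phi$ be the restriction of $\delta\phi$ to the triangles of $X$. For $G=\mathbb R$, the operator $\delta_X^*\delta_X$ is the upper Laplacian on edges. Its \emph{nontrivial} eigenvalues are those on the orthogonal complement of the coboundaries.

\begin{corollary}\label{cor:hodge}
With probability at least $1-n^{-K}$, all nontrivial eigenvalues of $\delta_X^*\delta_X$ lie in $[d-2\alpha\sqrt d,\,d+2\alpha\sqrt d]$, and, if $d>4\alpha^2$, the group $\pi_1(X)$ has Kazhdan's property (T).
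\end{corollary}

We turn to coboundary expansion. Let $|\phi|$ be the number of edges on which $\phi$ is nonzero, and define $|\delta_X\phi|$ in the same way for triangles. Let $\|\phi\|$ be the minimum of $|\phi+\phi'|$ over all coboundaries $\phi'$, and set
\[
h^1(X;G)=\min_{\|\phi\|>0}\frac{|\delta_X\phi|}{\|\phi\|}.
\]

\begin{theorem}\label{thm:cob}
For all $\varepsilon,K>0$ there is $d_0$ such that the following holds whenever $d_0\le d\le n-2$. With probability at least $1-n^{-K}$, a uniformly random $X\in\X_{n,d}$ satisfies
\[
\Big(\frac13-\varepsilon\Big)d\le h^1(X;G)\le\Big(\frac13+\varepsilon\Big)d
\]
for every nontrivial abelian group $G$. In particular $H_1(X;\mathbb Z)=0$.
\end{theorem}

The upper bound holds for every $X\in\X$, so almost all regular complexes of large degree are nearly optimal coboundary expanders. Compared with \cite{LuM,LLR}, Theorem \ref{thm:cob} treats the uniform model, identifies the constant, and covers all abelian coefficients at once.

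We follow the scheme of \cite{CGJ,Zhu}: switchings, a size biased coupling, concentration of linear functions, and the Kahn--Szemer\'edi argument. The difficulty is that a member of $\X$ need not admit any small switching. We therefore switch along trails of uncontrolled length and control only their effect on one link. The resulting coupling never fails. Thus the error term that confines the method to degrees $O(n^{2/3})$ in \cite{CGJ,Zhu} does not appear.

\section{Size biased coupling}

Let $Z\ge0$ be a random variable with mean $\mu\in(0,\infty)$. A pair $(Z,Z^s)$ on one probability space is a \emph{size biased coupling} if $\E[Zg(Z)]=\mu\,\E g(Z^s)$ for all bounded measurable $g$. Write $\psi(t)=(1+t)\log(1+t)-t$. We need the following special case of \cite[Theorem 3.4]{CGJ}.

\begin{lemma}\label{lem:sb}
Let $(Z,Z^s)$ be a size biased coupling such that, almost surely, $Z^s-Z\le c$ and $\E[(Z^s-Z)_+\mid Z]\le\tau^2/\mu$. Then for all $t\ge0$,
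\[
\max\big\{\P(Z\ge\mu+t),\ \P(Z\le\mu-t)\big\}\le\exp\Big(-\frac{\tau^2}{c^2}\,\psi\Big(\frac{ct}{\tau^2}\Big)\Big).
\]
\end{lemma}

\section{Switching for regular 2-complexes}\label{sec:switch}

A \emph{signing} of a graph assigns $\pm1$ to each edge. It is \emph{balanced} if the signs at every vertex sum to zero. We write $e+x$ for $e\cup\{x\}$.

\begin{definition}[difference graph]
Let $X\in\X$ and let $x,x'$ be distinct vertices. The graph $F=F_{xx'}(X)$ on $V\setminus\{x,x'\}$ consists of the pairs $e$ such that exactly one of $e+x$ and $e+x'$ belongs to $X$. Put $\omega_e=1$ if $e+x\in X$ and $\omega_e=-1$ if $e+x'\in X$.
\end{definition}

The signing $\omega$ is balanced, because the pairs $wx$ and $wx'$ lie in equally many triangles for every $w$. Conversely, replace $\omega$ by any balanced signing of $F$, redistribute the triangles $e+x$, $e+x'$ for $e\in F$ accordingly, and leave all other triangles alone. No pair changes its number of triangles, so the result is in $\X$, and it has the same difference graph. We call the complexes obtained in this way the \emph{$xx'$-class} of $X$. These classes partition $\X$. For $d=1$, changing the signing is the cycle switch of \cite{GGM}. For larger $d$ we use pairings of the edges at each vertex, a classical device for Eulerian orientations (see \cite{Sch}).

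Fix a third vertex $u$. At every vertex $w\ne u$ of $F$, choose a partition of the edges at $w$ into pairs of opposite signs. Following these pairs decomposes $F$ into closed trails avoiding $u$, and \emph{excursions}, which start and end at $u$ and do not visit $u$ in between. Signs alternate along each trail. Every edge at $u$ is an end edge of exactly one excursion.

The two end edges of an excursion have opposite signs if its length is even, and the same sign if its length is odd. Call an odd excursion positive or negative according to that sign. Since $\omega$ is balanced at $u$, there are equally many positive and negative ones, say $r$ of each. Choose a partition of the odd excursions into pairs, each made of one positive and one negative excursion.

\begin{definition}[blocks and switchings]
All these choices together form a \emph{decoration} $\Theta$ of $X$ for $(u,x,x')$. A \emph{block} is an even excursion or one of the chosen pairs of odd excursions. To \emph{switch} a block is to reverse all its signs.
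\end{definition}

A \emph{random decoration} is obtained by choosing the pairings at the vertices uniformly and independently, and then pairing the odd excursions uniformly. For a block $b$, let $Y_b^{\pm}$ be the set of $y$ such that $uy\in b$ and $\omega_{uy}=\pm1$. By construction,
\begin{equation}\label{eq:Y}
|Y_b^+|=|Y_b^-|\le2.
\end{equation}

\begin{lemma}\label{lem:switch}
Let $X$ be uniform in $\X$ and let $\Theta$ be a random decoration for $(u,x,x')$. Fix $y\notin\{u,x,x'\}$.
\begin{enumerate}
\item Switching the block that contains $uy$ is a probability preserving bijection from the pairs $(X,\Theta)$ with $xy\notin L_u$, $x'y\in L_u$ to the pairs with $xy\in L_u$, $x'y\notin L_u$.
\item The edges added to $L_u$ by switching a block $b$ are $xz$ for $z\in Y_b^-$ and $x'z$ for $z\in Y_b^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a block is switched, signs still alternate along every trail, so every vertex other than $u$ remains balanced. By \eqref{eq:Y}, so does $u$. Paired odd excursions still have opposite signs. Thus the result is a complex in the same class, and $\Theta$ is a decoration of it with the same blocks. Switching the same block again restores $X$. The probability of $(X,\Theta)$ is
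\[
\Big(|\X|\ r!\prod_{w\ne u}\big(\tfrac12\deg_F(w)\big)!\Big)^{-1}.
\]
This is unchanged, because $2r$ is the number of odd excursions. The two events in (1) say that $uy$ is a negative, respectively positive, edge of $F$, which proves (1).

Reversing the sign of $e$ exchanges the triangles $e+x$ and $e+x'$. These contain $u$ only if $e=uz$ for some $z$. This gives (2).
\end{proof}

Now fix $u$ and write $L=L_u$. For an ordered pair $(x,y)$ of distinct vertices of $L$, define a random complex $X^{(xy)}$ as follows. If $xy\in L$, put $X^{(xy)}=X$. Otherwise choose $x'$ uniformly among the $d$ neighbors of $y$ in $L$, take a random decoration for $(u,x,x')$, and switch the block containing $uy$.

\begin{lemma}\label{lem:couple}
The complex $X^{(xy)}$ is distributed as $X$ conditioned on $xy\in L$.
\end{lemma}

\begin{proof}
Let $g:\X\to\mathbb R$. By Lemma \ref{lem:switch}(1),
\[
\E g(X^{(xy)})=\E[g(X)L_{xy}]+\frac1d\sum_{x'\notin\{u,x,y\}}\E\big[g(X)L_{xy}(1-L_{x'y})\big].
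\]
When $xy\in L$, exactly $n-2-d$ of the vertices $x'$ in the sum are not adjacent to $y$. So the right side equals $p^{-1}\E[g(X)L_{xy}]$. Taking $g=1$ shows that $\P(xy\in L)=p$, and the claim follows.
\end{proof}

\section{Concentration for linear functions of a link}

For a symmetric matrix $Q$ indexed by $V\setminus\{u\}$, put
\[
f_Q(L)=\sum_{x,y}Q_{xy}L_{xy},\qquad \mu=\sum_{x,y}Q_{xy}\,\E L_{xy},\qquad \tilde\sigma^2=\sum_{x,y}Q_{xy}^2\,\E L_{xy}.
\]

\begin{theorem}\label{thm:bennett}
Let $L$ be a vertex link of a uniformly random $X\in\X$. If $Q$ has entries in $[0,a]$ and $\mu>0$, then for all $t\ge0$,
\begin{equation}\label{eq:bennett}
\max\big\{\P(f_Q(L)\ge\mu+t),\ \P(f_Q(L)\le\mu-t)\big\}\le\exp\Big(-\frac{\tilde\sigma^2}{8a^2}\,\psi\Big(\frac{at}{\tilde\sigma^2}\Big)\Big).
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $Q$ has zero diagonal. Let $Z=f_Q(L)$. Independently of $X$, select the ordered pair $(x,y)$ with probability $pQ_{xy}/\mu$. Let $Z^s$ be the value of $f_Q$ on the link of $u$ in $X^{(xy)}$. By Lemma \ref{lem:couple},
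\[
\mu\,\E g(Z^s)=\sum_{x,y}Q_{xy}\,\E[L_{xy}\,g(Z)]=\E[Zg(Z)],
\]
so $(Z,Z^s)$ is a size biased coupling.

For a block $b$ of a decoration for $(u,x,x')$, set
\[
s_b=\sum_{y\in Y_b^-}Q_{xy},\qquad s_b'=\sum_{y\in Y_b^+}Q_{x'y}.
\]
By Lemma \ref{lem:switch}(2), switching $b$ increases $f_Q$ by at most $2(s_b+s_b')$. Hence $Z^s-Z\le8a$ by \eqref{eq:Y}.

Given $X$, a switching is performed with the vertices $(x,y,x')$ only if $uy$ is a negative edge of $F_{xx'}$. Each such choice has probability $pQ_{xy}/(\mu d)$. Grouping the vertices $y$ by blocks, we obtain
\begin{equation}\label{eq:var}
\E[(Z^s-Z)_+\mid X]\le\frac{2p}{\mu d}\sum_{x\ne x'}\E\Big[\sum_b s_b(s_b+s_b')\,\Big|\,X\Big].
\end{equation}
By \eqref{eq:Y} and the Cauchy--Schwarz inequality,
\[
s_b(s_b+s_b')\le\tfrac32s_b^2+\tfrac12(s_b')^2\le3\sum_{y\in Y_b^-}Q_{xy}^2+\sum_{y\in Y_b^+}Q_{x'y}^2.
\]
The sets $Y_b^-$ are disjoint and consist of neighbors of $x'$ in $L$. The sets $Y_b^+$ are disjoint and consist of neighbors of $x$. Therefore the sum over $x\neq x'$ in \eqref{eq:var} is at most
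\[
\sum_{x,x',y}\big(3Q_{xy}^2L_{x'y}+Q_{x'y}^2L_{xy}\big)=4d\sum_{x,y}Q_{xy}^2=\frac{4d\tilde\sigma^2}p.
\]
It follows that $\E[(Z^s-Z)_+\mid X]\le8\tilde\sigma^2/\mu$. Now apply Lemma \ref{lem:sb} with $c=8a$ and $\tau^2=8\tilde\sigma^2$.
\end{proof}

\section{The Kahn--Szemer\'edi argument}

The argument of \cite{FKS} splits the quadratic form of a graph into light and heavy couples. A net argument handles the light couples, and upper tail bounds for edge counts handle the heavy ones. Cook, Goldstein and Johnson showed that an inequality such as \eqref{eq:bennett} supplies all the probabilistic input. The next statement is a special case of \cite[Proposition 2.4]{CGJ}.

\begin{lemma}\label{lem:KS}
Let $L$ be the adjacency matrix of a random $d$-regular graph on $N$ vertices, with any distribution. Suppose that $\E L_{xy}\le2d/N$ for all $x,y$, that $\|\E L-\frac dN\one\one^\top\|_{\rm HS}\le\sqrt d$, and that \eqref{eq:bennett} holds for all $a,t>0$ and all symmetric $Q$ with entries in $[0,a]$ and $\mu>0$. Then for every $K>0$ there is $\alpha$, depending only on $K$, such that
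\[
\P\big(\lambda(L)\ge\alpha\sqrt d\big)\le N^{-K}+4e^{-N}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:links}]
Put $N=n-1$. The off-diagonal entries of $\E L_u$ equal $d/(N-1)\le 2d/N$, and its diagonal vanishes. Hence
\[
\Big\|\E L_u-\frac dN\one\one^\top\Big\|_{\rm HS}^2=\frac{d^2}{N-1}\le d.
\]
By Theorem \ref{thm:bennett}, Lemma \ref{lem:KS} applies to each link. We use it with $K+2$ in place of $K$ and sum over $u$. The failure probability is at most $n(N^{-K-2}+4e^{-N})$, which is at most $n^{-K}$ for $n\ge n_0(K)$. For smaller $n$ it suffices to take $\alpha\ge\sqrt{n_0}$, because $\lambda(X)\le d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hodge}]
The first assertion follows by Garland's method \cite{Ga}, which we recall. Let $\phi$ be a real cochain and put $\phi_u=\phi(u,\cdot)$. If $\phi$ takes the values $a,b,c$ along the oriented boundary of a triangle, then
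\[
(a+b)^2+(b+c)^2+(c+a)^2=(a+b+c)^2+a^2+b^2+c^2.
\]
Summing over $X$ gives $\sum_u\phi_u^\top(dI-L_u)\phi_u=\|\delta_X\phi\|_2^2+d\|\phi\|_2^2$. Since $\sum_u\|\phi_u\|_2^2=2\|\phi\|_2^2$, we get
\[
\|\delta_X\phi\|_2^2-d\|\phi\|_2^2=-\sum_u\phi_u^\top L_u\phi_u .
\]
If $\phi$ is orthogonal to the coboundaries, then $\phi_u\perp\one$ for all $u$. The right side is then at most $2\lambda(X)\|\phi\|_2^2$ in absolute value.

For the second assertion, recall the criterion of \cite{BS,Zuk}: the fundamental group of a finite connected pure $2$-complex has property (T) if every link is connected and has normalized spectral gap greater than $1/2$. This holds when $\lambda(X)<d/2$.
\end{proof}

\section{Resampling a difference graph}

Theorem \ref{thm:cob} requires a union bound over $e^{\Omega(n^2)}$ cochains, which is too many for Theorem \ref{thm:bennett}. We will instead resample the whole signing of a difference graph. The next lemma shows that this produces nearly as much randomness as independent signs. Its proof adapts an induction of Csikv\'ari and Imolay \cite{CI} for Eulerian orientations. The spanning forest is added here to deal with parity.

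\begin{lemma}\label{lem:count}
Let $F$ be a graph with at most $n$ vertices, $|F|$ edges and maximum degree at most $2d$. If $F$ has a balanced signing, then it has at least $2^{|F|}(4d+2)^{-n}$ of them.
\end{lemma}

\begin{proof}
For an edge set $S$ and an integer vector $c$, let $\nu_S(c)$ count the signings of $S$ whose sum at each vertex $v$ is $c_v$. We use two facts.

First, $\nu_S(0)>0$ if and only if all degrees of $S$ are even and each component of $S$ has an even number of edges. Necessity is clear, and for sufficiency we alternate the signs along Euler tours.

Second, if two signings have the same vertex sums, then each is balanced on the set $J$ where they differ. Hence
\begin{equation}\label{eq:square}
\nu_S(c)^2=\sum_{J\subset S}\nu_J(0)\,\nu_{S\setminus J}(c).
\end{equation}

Let $R$ be a maximal forest in $F$. We claim that
\begin{equation}\label{eq:center}
\nu_{F\setminus R}(c)\le\nu_F(0)\qquad\text{for all }c.
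\end{equation}
We argue by induction on $|F|$. Write $a=\nu_{F\setminus R}(c)$ and $b=\nu_F(0)\ge1$. Suppose that $\emptyset\ne J\subset F\setminus R$ and $\nu_J(0)>0$. The graph $F\setminus J$ contains $R$, so its components have the same vertex sets as those of $F$. By the first fact it has a balanced signing, and the induction hypothesis applies to it. Using \eqref{eq:square} twice,
\[
a^2-a=\sum_{\emptyset\ne J\subset F\setminus R}\nu_J(0)\,\nu_{(F\setminus J)\setminus R}(c)\le\sum_{\emptyset\ne J\subset F}\nu_J(0)\,\nu_{F\setminus J}(0)=b^2-b.
\]
This includes the base case $F=R$, where the first sum is empty. As $t^2-t$ is strictly increasing on $[1,\infty)$, we conclude that $a\le b$.

The signings of $F\setminus R$ produce at most $(2d+1)^n$ different vectors $c$. Summing \eqref{eq:center} over them gives $2^{|F|-|R|}\le(2d+1)^n\nu_F(0)$. Finally, $|R|\le n$.
\end{proof}

A difference graph has maximum degree at most $2d$ and at most $dn$ edges. By Lemma \ref{lem:count}, a uniformly random balanced signing $\omega$ of it has density at most $(4d+2)^n$ with respect to independent signs. Consequently, if $|q_e|\le1/2$ for all $e$, then
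\begin{equation}\label{eq:mgf}
\E\exp\Big(\theta\sum_{e\in F}q_e\omega_e\Big)\le(4d+2)^n\,e^{\theta^2dn/8}\qquad(\theta\in\mathbb R).
\end{equation}

\section{Concentration for linear functions of $X$}

For a cochain $\phi$, let $B(\phi)\subset\binom V3$ be the set of all triples on which $\delta\phi\ne0$. Thus $|\delta_X\phi|=|X\cap B(\phi)|$.

\begin{theorem}\label{thm:global}
For every $\gamma>0$ there is $d_1$ such that, for $d\ge d_1$, the following holds with probability at least $1-e^{-n^2}$. For every abelian group $G$ and every cochain $\phi$ with values in $G$,
\[
\big|\,|\delta_X\phi|-p|B(\phi)|\,\big|\le2\gamma dn^2.
\]
\end{theorem}

To treat all groups together we count traces of the sets $B(\phi)$ on a small set of triples, as in the double sampling argument of Vapnik and Chervonenkis \cite{VC}. The use of Hadamard's inequality to control torsion is standard; compare \cite{HKP}.

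\begin{lemma}\label{lem:traces}
Let $\Sigma$ be a set of at most $2dn^2$ triples. As $G$ and $\phi$ vary, $B(\phi)\cap\Sigma$ takes at most $(2ed)^{n^2}$ values.
\end{lemma}

\begin{proof}
Put $r=\binom n2$ and orient all edges and triples. A cochain is then a homomorphism $\mathbb Z^r\to G$, and $\delta\phi(t)=\phi(\partial t)$, where $\partial t\in\mathbb Z^r$ has Euclidean length $\sqrt3$. Let $\Lambda$ be the lattice generated by the vectors $\partial t$ with $t\in\Sigma\setminus B(\phi)$. Since $\phi$ vanishes on $\Lambda$, we have $\Sigma\setminus B(\phi)=\{t\in\Sigma:\partial t\in\Lambda\}$. It therefore suffices to count the possible lattices.

A maximal linearly independent subset of the generators has at most $r$ elements. By Hadamard's inequality it generates a lattice of covolume at most $3^{r/2}$ in its span. The integer lattice $\Lambda$ has covolume at least $1$, so this sublattice has index at most $3^{r/2}\le 2^r$ in $\Lambda$. Adding a generator that lies outside the current sublattice at least halves the index. Thus $\Lambda$ is generated by at most $2r\le n^2$ vectors $\partial t$ with $t\in\Sigma$. The number of choices is at most $\sum_{j\le n^2}\binom{2dn^2}j\le(2ed)^{n^2}$.
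\end{proof}

Let $T\in\mathbb R^{\binom V3}$ be the indicator vector of $X$. Permutations of $V$ act on this space. Let $M=\{x_1x_1',\dots,x_mx_m'\}$ be a matching on $V$ with $m=\lfloor n/2\rfloor$, and let $\tau_i$ be the transposition of $x_i$ and $x_i'$. Put
\[
P_i=\tfrac12(I+\tau_i),\qquad P_M=P_1\cdots P_m .
\]
The $P_i$ are commuting orthogonal projections, and they preserve $[0,1]^{\binom V3}$.

\begin{lemma}\label{lem:mart}
For fixed $M$ and $\gamma>0$, the probability that $|\langle\one_{B(\phi)},T-P_MT\rangle|\ge\gamma dn^2$ for some $G$ and $\phi$ is at most
\[
2(2ed)^{n^2}(4d+2)^{n^2/2}e^{-4\gamma^2dn^2}.
\]
\end{lemma}

\begin{proof}
Let $X_0$ be uniform in $\X$. For $i=1,\dots,m$, choose $X_i$ uniformly from the $x_ix_i'$-class of $X_{i-1}$. Every $X_i$ is uniform in $\X$, so it is enough to bound the probability for $X_m$.

Let $T_i$ be the indicator of $X_i$. The projection $P_i$ takes the same value on all members of an $x_ix_i'$-class. Therefore $P_MT_m=P_MT_0$, and $T_i=P_iT_{i-1}+\xi_i$ with
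\[
\xi_i=\frac12\sum_{e\in F_i}\omega^{(i)}_e\big(\one_{\{e+x_i\}}-\one_{\{e+x_i'\}}\big).
\]
Here $F_i=F_{x_ix_i'}(X_{i-1})$, and given $X_0,\dots,X_{i-1}$ the signing $\omega^{(i)}$ is a uniformly random balanced signing of $F_i$. Iterating, we get for any set $B$ of triples
\[
\langle\one_B,T_m-P_MT_m\rangle=\sum_{i=1}^m\langle P_{i+1}\cdots P_m\one_B,\ \xi_i\rangle .
\]
The $i$th term has the form $\sum_eq_e\omega_e^{(i)}$, where the numbers $|q_e|\le1/2$ are determined by $B$ and $X_{i-1}$. Apply \eqref{eq:mgf} conditionally to each term, with $\theta=\pm8\gamma$. Since $m\le n/2$, Markov's inequality yields
\begin{equation}\label{eq:fixedB}
\P\big(|\langle\one_B,T_m-P_MT_m\rangle|\ge\gamma dn^2\mid X_0\big)\le2(4d+2)^{n^2/2}e^{-4\gamma^2dn^2}.
\end{equation}

Let $\Sigma$ be the support of $P_MT_0$, which is determined by $X_0$. Each triple has at most $8$ images under the group generated by the $\tau_i$. Hence $|\Sigma|\le8|X_0|\le2dn^2$. Also $T_m\le8P_MT_m=8P_MT_0$ entrywise, so $T_m-P_MT_m$ is supported on $\Sigma$. The inner product in \eqref{eq:fixedB} thus depends on $B$ only through $B\cap\Sigma$. A union bound over the traces in Lemma \ref{lem:traces}, taken conditionally on $X_0$, completes the proof.
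\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
There are at most $n^n$ matchings. By Lemma \ref{lem:mart}, if $d\ge d_1(\gamma)$, then with probability at least $1-e^{-n^2}$ we have
\begin{equation}\label{eq:allM}
|\langle\one_{B(\phi)},T-P_MT\rangle|\le\gamma dn^2\qquad\text{for all }M,\ G,\ \phi .
\end{equation}

We now average over $M$. Let $W=T-p\one$. If $I\subset V$ and $|I|\le2$, the sum of $W$ over the triples containing $I$ is zero. Fix a triple $t$. By inclusion--exclusion, the sum of $W_s$ over the triples $s$ with $s\cap t=I$ is $(-1)^{3-|I|}W_t$ for every $I\subset t$.

Choose $M$ uniformly, and let $\sigma$ be the product of a uniformly random subset of its transpositions. Then $(\E_MP_MW)_t=\E W_{\sigma t}$. The law of $\sigma$ is invariant under conjugation. So, conditioned on $|\sigma t\cap t|=j$, the triple $\sigma t$ is uniform among the $\binom3j\binom{n-3}{3-j}$ possibilities. It follows that $\E_MP_MW=\rho W$, where
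\[
\rho=\sum_{j=0}^3(-1)^{3-j}\binom{n-3}{3-j}^{-1}\P(|\sigma t\cap t|=j)=\P(\sigma t=t)+O(1/n).
\]
With probability $1-O(1/n)$, all three vertices of $t$ are matched to vertices outside $t$. Hence $\rho=1/8+O(1/n)$. As $n>d_1$, we may assume that $\rho\le1/2$. Since $P_M\one=\one$, we have
\[
(1-\rho)W=\E_M(T-P_MT).
\]
Now \eqref{eq: allM} gives $|\langle\one_{B(\phi)},W\rangle|\le2\gamma dn^2$, which is the assertion.
\end{proof}

\section{Proof of Theorem \ref{thm:cob}}

Theorem \ref{thm:global} handles cochains that are far from the coboundaries. For the others we use Theorem \ref{thm:links} and a local counting argument of the kind found in \cite{LuM,KKL}. Put $\eta=1/60$ and $\beta=\eta^3/8$.

\begin{lemma}\label{lem:small}
Let $X\in\X$ satisfy $\lambda(X)\le\eta d$. Then every cochain $\phi$ with $\|\phi\|\le\beta n^2$, over any abelian group, satisfies $|\delta_X\phi|\ge d\|\phi\|/3$.
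\end{lemma}

\begin{proof}
Adding a coboundary, we may assume that $|\phi|=\|\phi\|$. Let $\Phi$ be the graph of edges on which $\phi\ne0$, and let $N=n-1$. The eigenvalue bound implies that, in any link and for any set $S$ of its vertices,
\begin{equation}\label{eq:mix}
2e(S)\le\frac{d|S|^2}N+\eta d|S|,\qquad e(S,S^c)\ge(1-\eta)d\,\frac{|S|(N-|S|)}N .
\end{equation}

Call a vertex \emph{heavy} if its degree in $\Phi$ exceeds $\eta N$, and \emph{light} otherwise. Call a triangle of $X$ \emph{exceptional} if it has at least two heavy vertices, or two edges of $\Phi$ meeting at a light vertex. There are at most $2|\Phi|/(\eta N)$ heavy vertices. Since $|\Phi|\le\beta n^2\le4\beta N^2$, they span at most $\eta|\Phi|$ pairs, which lie in at most $\eta d|\Phi|$ triangles. By \eqref{eq:mix}, a light vertex $v$ is the meeting point of two edges of $\Phi$ in at most $\eta d\deg_\Phi(v)$ triangles. In total there are at most $3\eta d|\Phi|$ exceptional triangles.

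We count incidences of two types:
\begin{enumerate}
\item[(a)] an edge of $\Phi$ with two light ends, and a triangle of $X$ containing it;
\item[(b)] a heavy vertex $v$, and a triangle $vxy\in X$ with $\phi(v,x)\ne\phi(v,y)$.
\end{enumerate}
Each edge as in (a) has $d$ incidences. For a heavy vertex $v$, let $s_g$ be the number of $x$ with $\phi(v,x)=g$. Adding a suitable coboundary shifts $\phi(v,\cdot)$ by any constant and changes no other edge. So minimality gives $s_g\le s_0$ for all $g$. By \eqref{eq:mix}, the number of incidences at $v$ is at least
\[
\frac{(1-\eta)d}{2N}\sum_gs_g(N-s_g)\ge\frac{(1-\eta)d}2(N-s_0)=\frac{(1-\eta)d}2\deg_\Phi(v).
\]
Altogether there are at least $(1-\eta)d|\Phi|/2$ incidences, and each triangle takes part in at most three.

Consider a triangle that is not exceptional. If it has an incidence of type (a), then it has exactly one edge in $\Phi$. Hence $\delta\phi\ne0$ on it, and it has no other incidence. If it has an incidence of type (b) at $v$, then $x$ and $y$ are light and one of $vx,vy$ is in $\Phi$. This forces $xy\notin\Phi$. Hence $\delta\phi(v,x,y)=\phi(v,x)-\phi(v,y)\ne0$, and again there is no other incidence. We conclude that
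\[
|\delta_X\phi|\ge\Big(\frac{1-\eta}2-9\eta\Big)d|\Phi|\ge\frac d3|\Phi|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cob}]
Take $\gamma=\varepsilon\beta/2$, and apply Theorem \ref{thm:links} with $K+1$ in place of $K$. If $d_0$ is large enough, then with probability at least $1-n^{-K}$ we have both $\lambda(X)\le\eta d$ and the conclusion of Theorem \ref{thm:global}. Assume that these hold.

For $\|\phi\|\le\beta n^2$, the lower bound is Lemma \ref{lem:small}. Otherwise we use the cone argument of \cite{LiM,MW}. Fix a vertex $u$, and subtract from $\phi$ the coboundary of the function $x\mapsto\phi(u,x)$, with value $0$ at $u$. The result vanishes on the edges at $u$ and equals $\delta\phi(u,x,y)$ on any other edge $xy$. So at least $\|\phi\|$ triples of $B(\phi)$ contain $u$. Summing over $u$ gives $|B(\phi)|\ge n\|\phi\|/3$. Therefore, when $\|\phi\|>\beta n^2$,
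\[
|\delta_X\phi|\ge\frac{pn}3\|\phi\|-\varepsilon\beta dn^2\ge\Big(\frac13-\varepsilon\Big)d\|\phi\| .
\]

For the upper bound we use the extremal example of \cite{MW}. Split $V$ into parts $V_1,V_2,V_3$ whose sizes differ by at most one, and fix $g\ne0$. Let $\phi$ equal $g$ on $V_1\times V_2$, $-g$ on $V_2\times V_1$, and $0$ elsewhere. Then $B(\phi)$ consists of the triples meeting all three parts. If $\phi'$ is a coboundary, each such triple contains an edge in the support of $\phi+\phi'$. An edge lies in at most $\lceil n/3\rceil$ of these triples, so $\|\phi\|\ge|B(\phi)|/\lceil n/3\rceil$. Averaging over partitions shows that one of them has $|\delta_X\phi|\le p|B(\phi)|$. Thus every $X\in\X$ satisfies
\[
h^1(X;G)\le\frac{\lceil n/3\rceil}{n-2}\,d,
\]
which is at most $(1/3+\varepsilon)d$ when $d_0$, and hence $n$, is large.

Finally, we may assume that $\varepsilon<1/3$. Then $\operatorname{Hom}(H_1(X;\mathbb Z),G)=H^1(X;G)=0$ for every abelian group $G$. Taking $G=H_1(X;\mathbb Z)$ shows that this group is trivial.
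\end{proof}

\begin{remark}
The net argument behind Lemma \ref{lem:KS} does not give the sharp constant in Theorem \ref{thm:links}, and we obtain no information about expansion for small $d$, such as $d=3$. The method also stops at dimension two. In higher dimensions the difference of two links is a hypergraph, and we know of no substitute for the excursions of Section \ref{sec:switch}.
\end{remark}

\end{document}
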